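\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conj}{Conjecture}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\G}{\mathcal{G}_\infty}
\newcommand{\WL}{\mathrm{WL}}
\newcommand{\Homeo}{\mathrm{Homeo}^+}

\title{Left orderability, the Whitehead link and the Borromean rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that a rational homology sphere obtained by Dehn surgery on the Borromean rings has left orderable fundamental group if and only if it is not an L-space. Together with Santoro's work on taut foliations, this establishes the whole L-space conjecture for the surgeries on the Borromean rings, and in particular for those on the Whitehead link. It also shows that every non-trivial surgery on a hyperbolic two-bridge knot of genus one is left orderable.

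The orders come from an extension theorem for partially defined actions on the line, which allows one to change a filling slope at a fixed point of a meridian.
\end{abstract}

\section{Introduction}

The subject of this paper is the following conjecture of Boyer, Gordon and Watson \cite{BGW} and Juh\'asz \cite{J}. As usual, the trivial group is not considered left orderable.

\begin{conj}[L-space conjecture]\label{conj}
If $M$ is an irreducible rational homology $3$-sphere, then each of these properties implies the other two:
\begin{enumerate}[label=\arabic*)]
\item $M$ carries a coorientable taut foliation;
\item $M$ is not an L-space;
\item $\pi_1(M)$ is left orderable.
\end{enumerate}
\end{conj}

The implication $1)\Rightarrow 2)$ always holds \cite{OS,Bow,KR}, the implication $3)\Rightarrow 1)$ holds in Heegaard genus two \cite{Li}, and the conjecture is a theorem for graph manifolds \cite{BC,HRRW}.

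For surgeries on hyperbolic links, the first two properties are much better understood than the third. Let $\WL$ be the Whitehead link, with the chirality for which $(1,1)$-surgery gives the Poincar\'e sphere. Santoro \cite{S1} proved that, for non-zero rationals $r_1,r_2$, the manifold $S^3_{r_1,r_2}(\WL)$ is an L-space when $r_1,r_2\geq 1$ and has a coorientable taut foliation in all other cases. He later proved $1)\Leftrightarrow 2)$ for the surgeries on fibered hyperbolic two-bridge links \cite{S2} and on the Borromean rings \cite{S3}. Further results on two-bridge links are in \cite{SZ,LN}.

Concerning orders, Clay and Lu \cite{CL} showed that $S^3_{r_1,r_2}(\WL)$ is not left orderable when $r_1,r_2\geq 1$; the case of an integer coefficient was derived in \cite{S1} from \cite{RSS}. In the remaining region, left orderability has been obtained under additional hypotheses. In \cite{S1} it is proved when $r_i=p_i/q_i$ with $|q_i|\equiv 1 \pmod{p_i}$ for both $i$, by an Euler class computation. When one coefficient is an integer the manifold is a filling of a punctured torus bundle, and the theorems of Zung \cite{Zu} and Zhao \cite{Zh2} apply. When one coefficient is $1/n$ it is a surgery on a twist knot, and representations into $\widetilde{SL}_2(\R)$ give intervals of left orderable slopes; see for example \cite{HT,KTT,Gao}.

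We remove all these hypotheses, and we do so for the Borromean rings $\B$. Our main result is:

\begin{theorem}\label{main}
Let $r=(r_1,r_2,r_3)$ be a triple of non-zero rationals and let $M=S^3_r(\B)$. The following are equivalent:
\begin{enumerate}[label=\alph*)]
\item $r\notin[1,\infty)^3\cup(-\infty,-1]^3$;
\item $M$ carries a coorientable taut foliation;
\item $M$ is not an L-space;
\item $\pi_1(M)$ is left orderable.
\end{enumerate}
\end{theorem}

The equivalence of a), b) and c) is the result of \cite{S3}. Our contribution is their equivalence with d). If a coefficient is zero then $M$ is not a rational homology sphere. If a coefficient is $\infty$, the only rational homology spheres that occur are $S^3$, lens spaces and their connected sums, and these have none of the properties b), c), d). Hence Conjecture~\ref{conj} holds for every surgery on $\B$ to which it applies.

Filling one or two components of $\B$ gives two consequences. The first completes the main theorem of \cite{S1}.

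\begin{cor}\label{whitehead}
Let $r_1,r_2$ be non-zero rationals. Then $\pi_1(S^3_{r_1,r_2}(\WL))$ is left orderable if and only if $r_1<1$ or $r_2<1$. In particular, the L-space conjecture holds for all surgeries on the Whitehead link.
\end{cor}

\begin{cor}\label{knots}
Let $K$ be a two-bridge knot of genus one that is not a trefoil, for instance a hyperbolic twist knot. Then $\pi_1(S^3_r(K))$ is left orderable for every $r\in\Q$.
\end{cor}

To our knowledge, the figure-eight knot \cite{Zu} is the only knot for which Corollary~\ref{knots} was known.

The two directions of Theorem~\ref{main} are proved separately. For the L-spaces we use two identities in the fundamental group to obtain the following result, which also gives a short proof of the theorem of Clay and Lu quoted above.

\begin{theorem}\label{fixed}
Let $r_1,r_2,r_3\geq 1$ be rationals. Every action of $\pi_1(S^3_r(\B))$ on $\R$ by orientation preserving homeomorphisms has a global fixed point.
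\end{theorem}

For the other surgeries we work with the group $\G$ of germs at $+\infty$ of orientation preserving homeomorphisms of $\R$, which is left orderable.

\begin{theorem}\label{germs}
Let $r_1,r_2>0$ and $r_3<1$ be rationals. There is a non-trivial homomorphism $\pi_1(S^3_r(\B))\to\G$.
\end{theorem}

To prove it we let one meridian act as the translation by $1$. Two of the relations of the link group then become a recursion, which computes the other two meridians from their values further to the left. We start the recursion from an explicit action in which one or two longitudes are trivial, and we switch to the desired slopes at fixed points of the meridians. The main point, Theorem~\ref{extension}, is that the recursion never gets stuck. The old slopes survive only on a negative half-line, so they are invisible in $\G$.

Germs at infinity were used to order $3$-manifold groups by Zhao \cite{Zh1,Zh2}, in connection with foliations with one-sided branching. The idea of completing partially defined holonomy maps to an action on the line appears, in a different form, in Zung's work \cite{Zu}.

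\medskip
\textbf{Structure of the paper.} Section~\ref{sec:L} fixes a presentation of the groups and proves Theorem~\ref{fixed}. Section~\ref{sec:actions} is devoted to Theorem~\ref{germs}: we introduce partial maps in Subsection~\ref{sub:background}, prove the extension theorem in Subsection~\ref{sub:constructing}, and apply it in Subsection~\ref{sub:case}. Section~\ref{sec:order} contains the proofs of Theorem~\ref{main} and of its corollaries.

\section{L-spaces}\label{sec:L}

We begin with a presentation. Given rationals $r_i=p_i/q_i$ in lowest terms, with $q_i>0$, let $G(r)$ be the group with generators $x,y,z,X,Y,Z$ and relations
\begin{gather}
zy=yXz,\qquad xz=zYx,\qquad yx=xZy,\label{rel1}\\
xX=Xx,\qquad yY=Yy,\qquad zZ=Zz,\label{rel2}\\
X^{q_1}=x^{p_1},\qquad Y^{q_2}=y^{p_2},\qquad Z^{q_3}=z^{p_3}.\label{rel3}
\end{gather}
By \eqref{rel1} it is generated by $x,y,z$. The presentation is invariant under cyclic permutation, so $G(r_1,r_2,r_3)\cong G(r_2,r_3,r_1)$.

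\begin{lemma}\label{presentation}
We have $\pi_1(S^3_r(\B))\cong G(r)\cong G(-r)$.
\end{lemma}

\begin{proof}
Take the standard diagram of $\B$, made of three round circles permuted by a rotation of order three, and orient it invariantly. Label the components so that $K_1$ passes twice under $K_2$, $K_2$ twice under $K_3$, and $K_3$ twice under $K_1$. Each component consists of two arcs, one outside and one inside the circle it passes under. Let $x,y,z$ be the Wirtinger generators of the outer arcs and $x',y',z'$ those of the inner arcs. After possibly reversing all three orientations, the Wirtinger relations are
\[
x'=yxy^{-1}=y'xy'^{-1}
\]
and their cyclic permutations. Eliminating $x',y',z'$ gives \eqref{rel1} and \eqref{rel2}, where
\[
X=y^{-1}y'=y^{-1}zyz^{-1},\qquad Y=z^{-1}xzx^{-1},\qquad Z=x^{-1}yxy^{-1}.
\]
These words record the undercrossings of $K_1,K_2,K_3$, and no component crosses itself. So they are the canonical longitudes, up to an inversion which by symmetry is the same for all three. Therefore there is a sign $\varepsilon$, independent of $r$, with $\pi_1(S^3_r(\B))\cong G(\varepsilon r)$.

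Finally, $\B$ can be realised by three ellipses in the coordinate planes, and then a reflection of $S^3$ preserves each component. Hence $S^3_{-r}(\B)$ and $S^3_r(\B)$ are homeomorphic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{fixed}]
Since $p_1$ and $q_1$ are coprime, there is $u\in G(r)$ with $x=u^{q_1}$ and $X=u^{p_1}$. As $r_1\geq 1$, the element $x_*=x^{-1}X$ is a non-negative power of $u$. Thus, in any action on $\R$, the element $x_*$ fixes the points fixed by $x$, and it never moves a point in the direction opposite to $x$. The same holds for $y_*=y^{-1}Y$ and $z_*=z^{-1}Z$.

Using the three relations \eqref{rel1} in turn we get
\[
yx=xz\,z_*y=zy\,y_*xz_*y=yx\,x_*zy_*xz_*y,
\]
and so
\begin{equation}\label{id1}
x_*\cdot z\cdot y_*\cdot x\cdot z_*\cdot y=1.
\end{equation}
The first two relations in \eqref{rel1} also give $y^{-1}=xx_*zy^{-1}z^{-1}$ and $x=y^{-1}y_*^{-1}z^{-1}xz$. Substituting the former in the latter gives
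\begin{equation}\label{id2}
x_*\cdot (zy^{-1}z^{-1})\cdot y_*^{-1}\cdot (z^{-1}xz)=1.
\end{equation}

We use the following observation. If a product of increasing homeomorphisms is the identity, and every factor $g$ satisfies $g(s)\geq s$, then every factor fixes $s$. The same is true with $g(s)\leq s$.

Consider an action of $G(r)$ with no global fixed point, and suppose that $z$ fixes a point $s$. If $x(s)$ and $y(s)$ are both $\geq s$ or both $\leq s$, the observation applies to \eqref{id1}. Otherwise it applies to \eqref{id2}. In either case $x$ and $y$ fix $s$, which is impossible. So $z$ has no fixed point, and by cyclic symmetry neither do $x$ and $y$.

Each of $x,y,z$ therefore moves all points in one direction, and its conjugates move them in the same direction. By \eqref{id2} the directions of $x$ and $y$ agree. By cyclic symmetry all three directions agree, and this contradicts \eqref{id1}.
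\end{proof}

\section{Actions on the line}\label{sec:actions}

Throughout this section maps are composed from right to left, $T_\gamma$ is the translation $s\mapsto s+\gamma$, and $z=T_1$.

\subsection{Background}\label{sub:background}

\begin{definition}
A \textbf{ray map} is an increasing homeomorphism
\[
f\colon(-\infty,D(f))\longrightarrow(-\infty,R(f)),\qquad D(f),R(f)\in\R\cup\{\infty\}.
\]
We set $N(f)=\max\{D(f),R(f)\}$. The \textbf{type} of $f$ records which of $R(f)<D(f)$, $R(f)=D(f)$ and $R(f)>D(f)$ holds.
\end{definition}

We write $f(D(f))=R(f)$, although $D(f)$ is not in the domain of $f$. We write $f\subset g$ if $g$ extends $f$. Ray maps are composed on the largest domain where this makes sense, and compositions and inverses of ray maps are ray maps. The union of an increasing sequence of ray maps is a ray map, and such unions commute with composition and inversion.

We say that a ray map $u$ \textbf{fixes} $c$ if either $c=-\infty$, or $c$ is a real number with $c\leq D(u)$ and $u(c)=c$. In that case $u_c$ denotes the ray map with the same domain as $u$ that is the identity below $c$ and equals $u$ above $c$. Thus $u_{-\infty}=u$.

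It is convenient to regard $\R\cup\{\infty\}$ as a proper initial segment of a longer line $\Lambda\cong\R$. For $F\in\Homeo(\Lambda)$ and $m\in\R\cup\{\infty\}$, let $F|m$ be the restriction of $F$ to
\[
\{s : s<m \text{ and } F(s)<m\}.
\]
This is a ray map with $N(F|m)=m$, and its type is given by the position of $F(m)$ relative to $m$. Every ray map $f$ extends to some $F\in\Homeo(\Lambda)$, and then $f=F|N(f)$. If $F$ and $H$ commute and never move a point in opposite directions, then $H(s)$ lies between $s$ and $FH(s)$, and so
\begin{equation}\label{trunc}
(F|m)(H|m)=(FH)|m.
\end{equation}

\begin{lemma}\label{powers}
Let $u$ be a ray map that fixes $c$, let $p,q\geq 1$ be integers, and put $x=u^q$ and $X=(u_c)^p$.
\begin{enumerate}[label=(\roman*)]
\item The maps $u,x,X$ have the same type and the same value of $N$. In particular, $D$ is infinite for all or for none of them, and the same holds for $R$.
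\item We have $xX=Xx$. If $x^{-1}(s)$ and $x^{-1}X(s)$ are defined, then $Xx^{-1}(s)$ is defined and equals $x^{-1}X(s)$.
\item Every fixed point of $x$ is fixed by $X$. If $s\leq D(X)$ and $X(s)<s$, then $s\leq D(x)$ and $x(t)<t$ for all $t\in[X(s),s]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $u=U|m$ with $m=N(u)$. Let $U_c$ be the identity below $c$ and equal to $U$ above $c$; it commutes with $U$. By \eqref{trunc} we have $x=U^q|m$ and $X=U_c^p|m$.

Since $c\leq m$, the maps $U$, $U^q$ and $U_c^p$ all fix $m$ or all move it in the same direction. This gives (i). The first claim of (ii) follows from \eqref{trunc}. For the second, the points $U^{-q}(s)$ and $U_c^pU^{-q}(s)=U^{-q}U_c^p(s)$ are both less than $m$, so the former is in the domain of $X$. For (iii), note that $U^q$ and $U$ have the same fixed points. If $X(s)<s$, then $[X(s),s]$ lies in an interval on which $U(t)<t$, and $s\leq m$.
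\end{proof}

\begin{lemma}\label{roots}
Let $u,f$ be ray maps and let $q\geq 1$. If $u^q\subset f$, there is a ray map $\tilde u\supset u$ with $\tilde u^q=f$.
\end{lemma}

\begin{proof}
Passing to inverses if necessary, we may assume $R(u)\leq D(u)=m$. Extend $f$ to $F\in\Homeo(\Lambda)$. Then $u$ maps $(-\infty,m)$ into itself, and there it satisfies $u^q=F$ and commutes with $F$. In particular $F(m)\leq m$.

Let $m'$ be the least fixed point of $F$ with $m'\geq m$, or the upper end of $\Lambda$ if there is none. Every $s<m'$ satisfies $F^n(s)<m$ for large $n$, and we put $U(s)=F^{-n}uF^n(s)$. This does not depend on $n$, and it defines a homeomorphism of $(-\infty,m')$ that extends $u$ and satisfies $U^q=F$. Above $m'$ let $U$ be any $q$-th root of $F$. Such a root exists because $F$ is conjugate to a translation on each component of the complement of its fixed set.

Since $N(u)\leq N(f)$, the map $\tilde u=U|N(f)$ extends $u$. By \eqref{trunc}, $\tilde u^q=F|N(f)=f$.
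\end{proof}

\begin{lemma}\label{dichotomy}
Let $f,h$ be ray maps with $fz=hf$.
\begin{enumerate}[label=(\roman*)]
\item If $D(f)<\infty$, then $D(h)=f(D(f)-1)<R(f)=R(h)$.
\item If $D(f)=\infty$, then $R(f)\leq D(h)$ and $h(R(f))=R(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $D(hf)=D(f)-1$ and $R(hf)=R(f)$. In the first case the domain of $hf$ is smaller than that of $f$. So the domain of $h$ is properly contained in the range of $f$, it ends at $f(D(hf))$, and $R(hf)=R(h)$. In the second case $h$ is defined on the whole range of $f$, and $R(hf)=h(R(f))$.
\end{proof}

\subsection{Constructing actions}\label{sub:constructing}

Fix positive integers $p_1,q_1,p_2,q_2$ and two points $c_1,c_2\in\R\cup\{-\infty\}$. To ray maps $u,v$ that fix $c_1,c_2$ respectively we associate
\begin{equation}\label{assoc}
x=u^{q_1},\qquad X=(u_{c_1})^{p_1},\qquad y=v^{q_2},\qquad Y=(v_{c_2})^{p_2},\qquad w=y^{-1}.
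\end{equation}
Thus $X$ is trivial below $c_1$, while $X^{q_1}=x^{p_1}$ above $c_1$, and likewise for $Y$.

\begin{definition}\label{seed}
The pair $(u,v)$ is a \textbf{seed of slope} $\gamma\in\R$ if
\begin{equation}\label{incl}
x\subset zYxz^{-1},\qquad w\subset Xzwz^{-1},
\end{equation}
and $x^{-1}yxy^{-1}$ agrees with $T_\gamma$ near $-\infty$.
\end{definition}

The inclusions \eqref{incl} are partial versions of the first two relations in \eqref{rel1}.

\begin{theorem}\label{extension}
Every seed $(u,v)$ of slope $\gamma$ extends to a pair of homeomorphisms of $\R$ whose associated maps $x,X,y,Y$, together with $z=T_1$ and $Z=T_\gamma$, satisfy \eqref{rel1} and \eqref{rel2}.
\end{theorem}

\begin{proof}
We first extend the seed by recursion. Put $(u_0,v_0)=(u,v)$. Suppose that $(u_n,v_n)$ is a seed, with associated maps $x_n,X_n,Y_n,w_n$. By \eqref{incl} and Lemma~\ref{roots} there are ray maps $u_{n+1}\supset u_n$ and $v_{n+1}\supset v_n$ with
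\[
x_{n+1}=zY_nx_nz^{-1},\qquad w_{n+1}=X_nzw_nz^{-1}.
\]
They still fix $c_1$ and $c_2$. All the associated maps have been extended, so $(u_{n+1},v_{n+1})$ is again a seed of slope $\gamma$.

From now on $u$ and $v$ denote the unions of these two sequences. Their associated maps satisfy
\begin{equation}\label{eq}
xz=zYx,\qquad wz=Xzw
\end{equation}
as ray maps, domains included. Lemma~\ref{dichotomy}, applied with $h=zY$ and with $h=Xz$, gives the following, where $\infty\pm1=\infty$.
\begin{enumerate}[label=(\alph*)]
\item If $D(x)<\infty$, then $D(Y)=x(D(x)-1)<R(x)=R(Y)+1$.
\item If $D(x)=\infty$, then $R(x)\leq D(Y)$ and $Y(R(x))=R(x)-1$.
\item If $D(w)<\infty$, then $D(X)-1=w(D(w)-1)<R(w)=R(X)$.
\item If $D(w)=\infty$, then $R(w)+1\leq D(X)$ and $X(R(w)+1)=R(w)$.
\end{enumerate}
We have to show that $u$ and $v$ are homeomorphisms of $\R$. Recall that $D(w)=R(y)$ and $R(w)=D(y)$. We use Lemma~\ref{powers}(i) repeatedly without further mention.

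\medskip
\emph{Step 1: $D(w)=\infty$.}
Suppose not. Then $R(y)$ is finite, and hence so is $R(Y)$. By (c) $D(X)$ is finite, and hence so is $D(x)$. Thus (a) applies, and $R(x)$ is finite too. Put $m=N(u)<\infty$ and $k=N(v)$.

By (a), $R(x)$ exceeds both $D(Y)$ and $R(Y)$, so $R(x)>k$. Together with (c) this gives
\[
R(X)=D(y)\leq k<R(x)\leq m.
\]
So $R(X)<N(X)$. It follows that $D(X)=D(x)=m$ and $R(x)<m$. The inequality in (c) now gives
\[
m-1<D(y)\leq k.
\]
If $R(Y)=k$, then $R(x)=k+1>m$ by (a), which is absurd. So $R(Y)<k$, and therefore $D(Y)=D(y)=k$. Now (a) and (c) read
\[
x(m-1)=k,\qquad X(m)=k.
\]
Since $x(m-1)>m-1$ and $x(m)<m$, the map $x$ has a fixed point $e\in(m-1,m)$. By Lemma~\ref{powers}(iii), $X$ also fixes $e$. But then
\[
k=x(m-1)<e<X(m)=k,
\]
a contradiction.

\medskip
\emph{Step 2: the ray maps $xw$ and $wxT_\gamma$ agree wherever both are defined.}
By \eqref{eq} and Lemma~\ref{powers}(ii),
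\[
xw\,z=xXzw=Xxzw=XzY\,xw,\qquad wx\,z=wzYx=Xz\,wYx.
\]
Suppose that $wx$ is defined at $s+1$. Then it is defined at $s$, and by the second formula $wY$ is defined at $x(s)$. Lemma~\ref{powers}(ii), applied to $y$ and $Y$, gives $wYx(s)=Ywx(s)$. Hence both $h=xw$ and $h=wxT_\gamma$ satisfy
\[
h(s+1)=XzY(h(s))\qquad\text{whenever $h(s+1)$ is defined.}
\]
They agree near $-\infty$, because $x^{-1}yxy^{-1}=T_\gamma$ there. The claim follows by induction.

\medskip
\emph{Step 3: $R(w)=\infty$.}
Put $\rho=R(w)$ and $\sigma=R(x)$, and suppose that $\rho$ is finite. By Step~1 and (d), $X(\rho+1)=\rho$. By Lemma~\ref{powers}(iii), $\rho$ is in the domain of $x$ and $x(\rho)<\rho$. So $xw$ is defined on all of $\R$, and its range ends at $x(\rho)$. By Step~2 it extends $wxT_\gamma$, whose range ends at $w(\sigma)$. Therefore
\begin{equation}\label{ineq}
w(\sigma)\leq x(\rho)<\min\{\rho,\sigma\}.
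\end{equation}
As $w(\infty)=\rho$, this shows that $\sigma$ is finite.

By Step~1 we have $R(y)=\infty$, and so $R(Y)=\infty$. Since $R(x)=\sigma$ is finite, this excludes (a). Hence (b) applies and $Y(\sigma)=\sigma-1$. By Lemma~\ref{powers}(iii), $\sigma\leq D(y)$ and $y(\sigma)<\sigma$. On the other hand, applying $y$ to the inequality $w(\sigma)<\sigma$ of \eqref{ineq} gives $\sigma<y(\sigma)$, a contradiction.

\medskip
\emph{Step 4: conclusion.}
By Steps 1 and 3, $y$ is a homeomorphism of $\R$, and hence so is $v$. By (d) we have $D(X)=R(X)=\infty$, so $u$ is a homeomorphism of $\R$ as well. The equations \eqref{eq} are now the first two relations of \eqref{rel1}. By Step~2 we have $xy^{-1}=y^{-1}xT_\gamma$, which is the third. The relations \eqref{rel2} follow from Lemma~\ref{powers}(ii) and from the fact that translations commute.
\end{proof}

\begin{cor}\label{seedgerm}
Let $r_1=p_1/q_1$ and $r_2=p_2/q_2$ be positive rationals in lowest terms, and let $r_3\in\Q$. If a seed of slope $r_3$ exists for some choice of $c_1,c_2$, then there is a non-trivial homomorphism $G(r)\to\G$.
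\end{cor}

\begin{proof}
The homeomorphisms given by Theorem~\ref{extension} satisfy \eqref{rel1}, \eqref{rel2} and $Z^{q_3}=z^{p_3}$. By \eqref{assoc}, the other two relations of \eqref{rel3} hold on $(c_1,\infty)$ and on $(c_2,\infty)$ respectively. So the germs at $+\infty$ satisfy all the relations of $G(r)$, and the germ of $z$ is non-trivial.
\end{proof}

\subsection{The Borromean rings case}\label{sub:case}

It remains to find seeds. We keep $p_1,q_1,p_2,q_2$ as above and write $r_2=p_2/q_2$. Negative slopes come from affine maps.

\begin{prop}\label{negative}
For every $\gamma<0$ there is a seed of slope $\gamma$.
\end{prop}

\begin{proof}
Choose $\lambda\in(0,1)$ such that
\[
\gamma=-\frac{(1-\lambda)^2}{r_2\lambda},
\]
and put $\eta=(\lambda-1)/r_2<0$. Take $c_1=0$ and $c_2=-\infty$. Define $u$ and $v$ on $(-\infty,0)$ by $u(s)=\lambda^{1/q_1}s$ and $v(s)=s+\eta/q_2$. Then $x,X,y,Y$ all have domain $(-\infty,0)$, and
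\[
x(s)=\lambda s,\qquad X(s)=s,\qquad y(s)=s+\eta,\qquad Y(s)=s+\lambda-1.
\]
For $s<0$ the map $zYxz^{-1}$ is defined at $s$, with value $\lambda(s-1)+(\lambda-1)+1=x(s)$. For $s$ in the domain $(-\infty,\eta)$ of $w$, the point $zwz^{-1}(s)=w(s)$ is negative, so it is in the domain of $X$ and is fixed by $X$. This proves \eqref{incl}. Finally, near $-\infty$ the map $x^{-1}yxy^{-1}$ is the translation by $\eta(1-\lambda)/\lambda=\gamma$.
\end{proof}

For the remaining slopes we use the classical way of writing a translation of length less than $1$ as a commutator of maps that commute with $z$ \cite{W,EHN}. We need to keep track of fixed points, so we recall the construction.

\begin{prop}\label{small}
For every $0\leq\gamma<1$ there is a seed of slope $\gamma$.
\end{prop}

\begin{proof}
Choose $\epsilon>0$ and $\ell$ with $\gamma+2\epsilon<\ell<1$. Let $\psi$ be the continuous function of period $1$ that decreases linearly from $\epsilon$ to $-\gamma-\epsilon$ on $[0,\ell]$ and increases linearly on $[\ell,1]$. Its slopes are greater than $-1$, so $x_0(s)=s+\psi(s)$ is a homeomorphism of $\R$ commuting with $z$.

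The displacements of $x_0$ and of $x_0T_\gamma$ are $\psi(s)$ and $\gamma+\psi(s+\gamma)$. Each vanishes exactly twice in a period and changes sign at each zero. Both maps move $0$ to the right, since $x_0(\gamma)\geq x_0(0)=\epsilon$. Let $a<0<b$ be consecutive fixed points of $x_0$, and let $a'<0<b'$ be consecutive fixed points of $x_0T_\gamma$.

A homeomorphism of an open interval that moves every point in a given direction is conjugate to the unit translation in that direction. So we can conjugate $x_0$ to $x_0T_\gamma$ by increasing homeomorphisms
\[
(a,b)\to(a',b'),\qquad (b,a+1)\to(b',a'+1),
\]
and the first can be chosen to fix $0$. Extending periodically gives $y_0\in\Homeo(\R)$ that commutes with $z$ and satisfies
\[
y_0(0)=0,\qquad x_0^{-1}y_0x_0y_0^{-1}=T_\gamma.
\]

Take $c_1=b\in(0,1)$ and $c_2=0$. Let $u$ be a $q_1$-th root of the homeomorphism $x_0$ of $(-\infty,b)$, and let $v$ be a $q_2$-th root of the homeomorphism $y_0$ of $(-\infty,0)$. Then $x$ and $y$ are restrictions of $x_0$ and $y_0$, while $X$ and $Y$ are the identity maps of $(-\infty,b)$ and $(-\infty,0)$. For $s<b$ we have $x(s-1)<b-1<0$, so $zYxz^{-1}(s)$ is defined and equals $x(s)$. For $s<0$ we have $zwz^{-1}(s)=w(s)<b$, so $Xzwz^{-1}(s)$ is defined and equals $w(s)$. Hence $(u,v)$ is a seed of slope $\gamma$.
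\end{proof}

\begin{proof}[Proof of Theorem~\ref{germs}]
Since $r_3<1$, Proposition~\ref{negative} or Proposition~\ref{small} provides a seed of slope $r_3$. Now apply Corollary~\ref{seedgerm} and Lemma~\ref{presentation}.
\end{proof}

\section{Orderability}\label{sec:order}

We collect the results from the literature that we need.

\begin{theorem}[{\cite[Theorem~3.1]{S3}}]\label{santoro}
For $r\in\Q^3$, the manifold $S^3_r(\B)$ is an L-space if and only if $r\in[1,\infty)^3\cup(-\infty,-1]^3$. For every other $r\in\Q^3$ it has a coorientable taut foliation.
\end{theorem}

\begin{theorem}[{\cite[Theorem~1.1]{BRW}}]\label{brw}
Let $M$ be a closed, connected, orientable, irreducible $3$-manifold. If $\pi_1(M)$ has a non-trivial homomorphism to a left orderable group, then $\pi_1(M)$ is left orderable.
\end{theorem}

\begin{theorem}[Navas; see \cite{M}]\label{navas}
The group $\G$ is left orderable.
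\end{theorem}

We also use two standard facts. A rational homology sphere with a coorientable taut foliation is irreducible \cite{No,Ro}. A countable left orderable group acts on $\R$ by orientation preserving homeomorphisms without a global fixed point.

\begin{proof}[Proof of Theorem~\ref{main}]
Conditions a), b) and c) are equivalent by Theorem~\ref{santoro} and the fact that L-spaces have no coorientable taut foliations \cite{OS,Bow,KR}. By Lemma~\ref{presentation}, the group $\pi_1(M)$ does not change if we permute $r$ cyclically or replace it by $-r$. Neither does condition a).

Suppose that a) fails. We may assume that all $r_i\geq 1$, and then $\pi_1(M)$ is not left orderable by Theorem~\ref{fixed}.

Suppose that a) holds. We may assume that at least two coefficients are positive. Either the remaining one is negative, or all three are positive and one of them is less than $1$. So after a cyclic permutation we have $r_1,r_2>0$ and $r_3<1$, and Theorem~\ref{germs} gives a non-trivial homomorphism $\pi_1(M)\to\G$. The rational homology sphere $M$ satisfies b), so it is irreducible. By Theorems~\ref{brw} and~\ref{navas}, $\pi_1(M)$ is left orderable.
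\end{proof}

\begin{proof}[Proof of Corollary~\ref{whitehead}]
Blowing down a $(+1)$-framed component of $\B$ turns the other two components into a Whitehead link. Their framings are unchanged because the linking numbers vanish. This link is $\WL$ rather than its mirror image: its $(1,1)$-surgery is an L-space by Theorem~\ref{santoro}, whereas $S^3_{-1,-1}(\WL)$ is not an L-space \cite{S1}. Hence
\[
S^3_{r_1,r_2}(\WL)=S^3_{r_1,r_2,1}(\B),
\]
and Theorem~\ref{main} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{knots}]
The two-bridge knots of genus one are the double twist knots with an even number of crossings in both twist regions. They are the images of the third component of $\B$ under $(1/m,1/n)$-surgery on the first two, where $m,n$ are non-zero integers, and $m=n=\pm1$ gives the trefoils. So $S^3_r(K)=S^3_{1/m,1/n,r}(\B)$, where $1/m$ and $1/n$ are neither both $\geq 1$ nor both $\leq -1$. For $r\neq 0$ the claim follows from Theorem~\ref{main}. The manifold $S^3_0(K)$ is irreducible \cite{Ga} and its fundamental group surjects onto $\Z$, so the case $r=0$ follows from Theorem~\ref{brw}.
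\end{proof}

\end{document}
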